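\documentclass[a4paper,11pt]{article}
\usepackage{amsthm, amsmath, amssymb, paralist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
}
\numberwithin{equation}{section}

\newcommand{\Af}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\par\medskip\noindent{\em Step} {#1}: \ {\em #2}.\par\medskip\noindent}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
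\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{A rational construction of all exceptional Freudenthal triple systems and Brown algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every Albert algebra can be obtained from the constructions of J.~Tits.
The next exceptional structures are the $56$-dimensional Freudenthal triple systems and the corresponding structurable algebras of skew-dimension one, the Brown algebras.
For these, an exhaustive construction has been available only up to field extensions of odd degree.

In this paper, we construct all of them, over every infinite field of characteristic not $2$ or $3$, by explicit formulas in eleven free parameters.
We deduce a positive solution of Noether's problem for the split simply connected group of type $E_7$.
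We also show that the Rost invariant does not classify these structures.
\end{abstract}

\vspace*{2ex}\noindent
{\tt MSC-2020} : 17A30, 17A40, 20G41, 14E08, 11E72

\noindent
{\tt keywords} : Freudenthal triple systems, structurable algebras, Brown algebras, exceptional groups, Noether's problem, Rost invariant

\section{Introduction}

In 1969, Robert Brown \cite{Br} described the groups of type $E_7$ by means of a skew-symmetric form and a quartic form on a space of dimension $56$, following earlier work of Freudenthal.
We call these objects {\em exceptional Freudenthal triple systems}.
They reappeared in Allison's theory of structurable algebras \cite{A}, where they correspond to the {\em Brown algebras}.
Like other structurable division algebras, Brown division algebras coordinatize algebraic groups of relative rank one, in this case of type $E_8$; see \cite{BDS}.

The reduced triple systems can be written down in terms of Albert algebras, and all Albert algebras are given by the two Tits constructions.
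The other triple systems, which include all those coming from division algebras, enter the classification only as unspecified ``forms''.
It has been a long-standing problem to construct all of them.

There are several partial answers.
The Cayley--Dickson process of Allison and Faulkner \cite{AF} and the work of Tits \cite{T} give anisotropic examples.
Boelaert and De Medts \cite{BD} showed that the exceptional Moufang quadrangles give rise to structurable division algebras of skew-dimension one, of dimension $8$, $16$ and $32$, and identified them by an explicit Galois descent.
De Medts \cite{D} described all forms in terms of hermitian cubic norm structures, which are themselves defined by axioms.
Closest to our purpose is a theorem of Petrov \cite{P}: {\em after an extension of odd degree}, every Lie algebra of type $E_7$ with a $56$-dimensional representation can be built from seven quaternion algebras subject to certain relations.

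We give a construction that requires neither an extension of the base field nor relations between its ingredients.
The input consists of a cubic \'etale algebra $L$, three elements of $L$, a scalar, and a scalar multiple of the square root of the discriminant of $L$.
These can be chosen freely outside an explicit hypersurface.
{\em Every exceptional Freudenthal triple system over an infinite field of characteristic not $2$ or $3$ arises in this way}; see Theorem~\ref{th:main}.

The same formulas show that {\em the field of rational $E_7$-invariants of $n \geq 3$ vectors in the $56$-dimensional representation is purely transcendental}; see Theorem~\ref{th:noether}.
This solves Noether's problem for the split simply connected group of type $E_7$.
Over the complex numbers, stable rationality was asserted by Bogomolov \cite{Bo} for all simply connected groups without factors of type $E_8$, but that paper is known to be incomplete already for spin groups; see the survey \cite{CS}.
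We know of no complete earlier proof for $E_7$ over any field, and ours is independent of \cite{Bo}.
A necessary condition, the triviality of the unramified cohomology of degree~$3$, was verified by Garibaldi \cite{G3}.

One might hope to complement the construction by a classification through invariants.
For the structurable algebras attached to Moufang quadrangles of type $E_8$, a cohomology class of degree $3$ determines the isotopy class \cite[Remark 7.7]{BD}.
In dimension $56$ the corresponding class is the Rost invariant, which detects the split system \cite{G2} and is closely related to isotropy \cite{GPS, GHZ}.
We show that {\em it does not determine a Brown division algebra up to isotopy}; see Theorem~\ref{th:rost}.

\subsubsection*{Organization of the paper}

Section~\ref{se:known} collects known facts, and reduces the problem to a subgroup of type $D_4 + 3A_1$ acting on sextuples of octonions.
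In section~\ref{se:inv}, we show that its general orbits are described by thirteen invariants satisfying two equations.
The crucial step is in section~\ref{se:solve}, where we solve these equations rationally without breaking the symmetry of triality.
This is possible because they conceal the determinant of a $3 \times 3$ matrix.
Section~\ref{se:main} contains the construction and its consequences.
Section~\ref{se:rost}, on the Rost invariant, is independent of sections~\ref{se:inv}--\ref{se:main}.

\section{Freudenthal triple systems and Brown algebras}\label{se:known}

Throughout, $K$ is a field of characteristic not $2$ or $3$, with separable closure $K_s$.
The letter $F$ denotes an arbitrary separably closed extension of $K$.

We write $N$, $T$ and $\sharp$ for the norm, trace and adjoint of a cubic \'etale algebra or an Albert algebra, and $a \times b = (a+b)^\sharp - a^\sharp - b^\sharp$.
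Triples of scalars are regarded as elements of the split cubic \'etale algebra.
They are thus multiplied componentwise, scalars are identified with constant triples, and
\[ N(a) = a_1a_2a_3, \qquad T(a) = a_1+a_2+a_3, \qquad a^\sharp = (a_2a_3,\, a_3a_1,\, a_1a_2). \]

\subsection{Definitions}

Let $J$ be the split Albert algebra over $K$, and let $V$ be the space of matrices
$v = \left(\begin{smallmatrix} k_1 & j_1 \\ j_2 & k_2 \end{smallmatrix}\right)$ with $k_1,k_2 \in K$ and $j_1,j_2 \in J$.
It carries the forms
\begin{align*}
\langle v, v' \rangle &= k_1k_2' - k_2k_1' + T(j_1,j_2') - T(j_2,j_1'), \\
q(v) &= 4k_1N(j_1) + 4k_2N(j_2) - 4T(j_1^\sharp, j_2^\sharp) + \bigl(T(j_1,j_2) - k_1k_2\bigr)^2 .
\end{align*}
There is a unique triple product on $V$ such that $\langle v_1, v_2v_3v_4 \rangle$ is a symmetric $4$-linear form with $\langle v, vvv \rangle = 12\,q(v)$.
This is the Freudenthal triple system of the structurable matrix algebra $M(J,1)$; see \cite[Example 3.21]{BD}.

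\begin{definition}
An {\em exceptional Freudenthal triple system} is a $K$-vector space with a skew-symmetric form and a triple product which becomes isomorphic to $V$ over $K_s$.
Isomorphisms are also called {\em isometries}.
Two systems are {\em similar} if they become isometric after multiplying the form and the product of one of them by the same non-zero scalar.
A {\em Brown algebra} is an algebra with involution which becomes isomorphic to $M(J,1)$ over $K_s$.
\end{definition}

\begin{theorem}[{\cite[2.8, 2.11]{AF}, \cite[4.11, 4.15]{G1}}]\label{th:dict}
Every Brown algebra carries an exceptional Freudenthal triple system, defined up to a scalar, and every such system comes from a Brown algebra.
Two Brown algebras are isotopic if and only if their triple systems are similar.
A Brown algebra is a division algebra if and only if its quartic form is anisotropic.
\end{theorem}

Let $G$ be the group of isometries of $V$.
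It is the split simply connected group of type $E_7$, and $H^1(K,G)$ classifies the exceptional Freudenthal triple systems up to isometry.
Put $v_+ = \left(\begin{smallmatrix} 1&0\\0&0 \end{smallmatrix}\right)$ and $v_- = \left(\begin{smallmatrix} 0&0\\0&1 \end{smallmatrix}\right)$.

\begin{theorem}[\cite{Br, F, SV}]\label{th:orbits}
Over a separably closed field $F$, the following hold.
\begin{compactenum}[\rm (i)]
\item Every $v$ with $q(v) \neq 0$ is $G(F)$-conjugate to an element of $Fv_+ + Fv_-$.
\item The subgroup of $G$ fixing $v_+$ and $v_-$ is the group of norm isometries of $J$, acting naturally on $j_1$ and contragrediently on $j_2$.
\item The norm isometries are transitive on the elements of any given non-zero norm, and the stabilizer of $1$ is $\Aut(J)$.
An element of $J$ whose characteristic polynomial has distinct roots can be diagonalized by an automorphism.
\end{compactenum}
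\end{theorem}

\subsection{A subgroup of type $D_4 + 3A_1$}

Write $J = K^3 \oplus V_1 \oplus V_2 \oplus V_3$, where $K^3$ is the diagonal and each $V_i$ is a copy of the split octonions.
We denote the octonion norm by $n$, and put $n(x,x') = n(x+x') - n(x) - n(x')$.
The norm of $J$ is
\[ \alpha_1\alpha_2\alpha_3 - \textstyle\sum_i \alpha_i n(x_i) + t(x_1,x_2,x_3), \]
where $t$ is trilinear.
For $\{i,j,l\} = \{1,2,3\}$, we define a product $V_i \times V_j \to V_l$ by
\[ n(x_ix_j, x_l) = t(x_1,x_2,x_3), \qquad \text{so that } x_ix_j = x_jx_i . \]
The automorphisms of $J$ fixing the diagonal form the group $\Spin_8$.
The group $S_3$ acts on $J$ by permuting rows and columns.
It permutes the $V_i$ and preserves $n$ and the products.
Both groups lie in $G$.

We have $V = C \oplus W$, where $C$ consists of the elements with $j_1$ and $j_2$ diagonal, and $W$ is formed by the off-diagonal parts of $j_1$ and $j_2$.
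An element of $W$ is a sextuple
\[ w = (x_{11}, x_{12};\ x_{21}, x_{22};\ x_{31}, x_{32}), \qquad x_{i1}, x_{i2} \in V_i . \]
It is well known that $G$ contains a group $\SL_2^3$ commuting with $\Spin_8$, whose factors are permuted by $S_3$.
The $i$-th factor acts on $W$ by linear substitutions in the pair $(x_{i1}, x_{i2})$, and $C \cong K^2 \otimes K^2 \otimes K^2$.

Let $H^\circ$ be the image of $\SL_2^3 \times \Spin_8$ in $G$, and let $H = H^\circ \rtimes S_3$.
The kernel of $\SL_2^3 \times \Spin_8 \to H^\circ$ has order $4$.
It consists of the triples of signs with product $1$, each paired with the central element of $\Spin_8$ that acts on $V_1, V_2, V_3$ by the same signs.
Since $C$ is the fixed space of $\Spin_8$, it is a subsystem of $V$.

The next lemma expresses the familiar fact that two general vectors have stabilizer $\Spin_8$.

\begin{lemma}\label{le:slice}
\begin{compactenum}[\rm (i)]
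\item The stabilizer of $C_F$ in $G(F)$ is $H(F)$.
\item Let $v_1 \in V_F$ with $q(v_1) \neq 0$.
There is a non-zero polynomial function $\Phi$ on $V_F$ with the following property.
If $F' \supseteq F$ is separably closed and $v_2 \in V_{F'}$ satisfies $\Phi(v_2) \neq 0$, then the subsystem generated by $v_1$ and $v_2$ is $G(F')$-conjugate to $C_{F'}$.
\end{compactenum}
\end{lemma}
\begin{proof}
(i) The restriction of $q$ to $C$ is a non-zero multiple of Cayley's hyperdeterminant.
A linear map preserving it permutes the pure tensors, so it lies in the group generated by $\GL_2(F)^3$ and the permutations of the factors.
Hence, if $g \in G(F)$ stabilizes $C_F$, we can multiply it by an element of $H(F)$ so that it acts on $C_F$ as a scalar.
This scalar is $\pm 1$, because $g$ preserves $\langle\,,\rangle$.
Since $-1 \in H(F)$, we may assume that $g$ fixes $C_F$ pointwise.
Then $g \in \Spin_8(F)$ by Theorem~\ref{th:orbits}(ii) and (iii).

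(ii) We may assume that $v_1 \in Fv_+ + Fv_-$.
Let $j_1, j_2$ be the entries of $v_2$ in $J$, and let $\Phi(v_2)$ be the product of the discriminant and the constant term of
\[ X^3 - T(j_1,j_2)X^2 + T(j_1^\sharp, j_2^\sharp)X - N(j_1)N(j_2). \]
This polynomial is invariant under norm isometries.
If $\Phi(v_2) \neq 0$, then by Theorem~\ref{th:orbits} we can make $j_1$ a non-zero scalar, and next make $j_2$ diagonal with distinct entries.
Now $v_1$ and $v_2$ lie in $C_{F'}$.

The subsystem they generate contains $v_1$ and $v_1v_1v_1$, hence $v_+$ and $v_-$.
The operator $v \mapsto v_+v_-v$ acts on the two copies of $J$ by opposite non-zero scalars, so the subsystem is the sum of $F'v_+ + F'v_-$ and of subspaces $J_1 \ni j_1$ and $J_2 \ni j_2$ of these two copies.
Triple products with $v_\pm$ give $J_1 \times J_1 \subseteq J_2$ and $J_2 \times J_2 \subseteq J_1$.
Since $1 \in J_1$ and $1 \times j = T(j) - j$, we get $J_1 = J_2$.
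This space contains $1$, $j_2$ and $j_2^\sharp$, which span the diagonal.
\end{proof}

\section{The invariants of six octonions}\label{se:inv}

In this section, we determine the general orbits of $H^\circ$ on $W$.
Let $Z \subseteq \Af^{13}$ be the variety of all $(d,m,\beta,\delta,s,y,z)$, where $d, m, \beta$ are triples and $\delta, s, y, z$ are scalars, such that
\[ \delta \neq 0, \qquad y\, N(d)\, N(d - \beta^2/\delta) \neq 0, \]
and
\begin{align}
y^2 &= T(dm^2) - 2N(m) - N(d) + 2T(m\beta) + 2s + \delta, \label{eq:I} \\
\delta z^2 &= \bigl(s - N(\beta)/\delta\bigr)^2 + \delta\, N(d - \beta^2/\delta). \label{eq:II}
\end{align}
The group $S_3$ acts on $Z$.
It permutes the entries of each triple, multiplies $y$ by the sign character, and fixes $\delta$, $s$ and $z$.

\begin{theorem}\label{th:inv}
There are an $H$-stable open subset $W^\circ \subseteq W$ and an $H^\circ$-invariant, $S_3$-equivariant morphism $I \colon W^\circ \to Z$ with the following property.
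For every separably closed $F$, the fiber in $W^\circ(F)$ over each point of $Z(F)$ is non-empty, and $H^\circ(F)$ acts simply transitively on it.
The stabilizers in the Lie algebra of $H^\circ$ are trivial as well.
\end{theorem}

\subsection{Definition of the invariants}

Let $\eps = \left(\begin{smallmatrix} 0&1\\-1&0 \end{smallmatrix}\right)$.
To $w \in W$ we attach three matrices $Q_i$ of trace zero, a tensor $c \in K^2 \otimes K^2 \otimes K^2$, and a triple $m$:
\begin{gather*}
Q_i = \bigl( n(x_{ia}, x_{ib}) \bigr)_{a,b}\; \eps^{-1}, \qquad c_{abe} = t(x_{1a}, x_{2b}, x_{3e}), \\
m_l = n(x_{i1}x_{j2},\, x_{i2}x_{j1}) - n(x_{i1}x_{j1},\, x_{i2}x_{j2}) \qquad (\{i,j,l\} = \{1,2,3\}).
\end{gather*}
For $i = 1,2$, let $\Lambda_i$ be the skew operator $x \mapsto x_{i1}(x_{i2}x) - x_{i2}(x_{i1}x)$ on $V_3$, and put
\[ y = \tfrac12\, n\bigl( [\Lambda_2, \Lambda_1]\, x_{31},\, x_{32} \bigr). \]
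All these are $\Spin_8$-invariant.
A substitution $g \in \GL_2$ in the $i$-th pair acts on the $i$-th factor of $c$, and replaces $Q_i$ by $\det(g)\, gQ_ig^{-1}$.
It multiplies $y$ and the $m_l$ with $l \neq i$ by $\det(g)$, since these are bilinear and alternating in that pair.

Let $[\,,]$ be the skew-symmetric form $\eps \otimes \eps \otimes \eps$ on tensors, and let $Q_i$ act on the $i$-th factor.
We often write $c = (R,S)$, where $R = (c_{1be})$ and $S = (c_{2be})$ are $2 \times 2$ matrices.
With $(R|S) = \det(R+S) - \det R - \det S$, we have
\[ [(R,S),(R',S')] = (R|S') - (S|R'). \]
Now define
\begin{equation}\label{eq:defs}
\begin{gathered}
d_i = -\det Q_i, \qquad \beta_i = [Q_ic, c], \qquad s = [Q_1Q_2Q_3c, c], \\
\delta = 4(R|S)^2 - 16 \det R \det S, \qquad z = \frac{1}{4\delta}\, \partial_c\delta\,(Q_1Q_2Q_3c),
\end{gathered}
\end{equation}
where $\partial_c\delta$ is the differential of $\delta$ at $c$, and $z$ is defined if $\delta \neq 0$.
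The function $\delta$ is four times the hyperdeterminant.
Hence all of $d, m, \beta, \delta, s, y, z$ are $H^\circ$-invariant.
The group $S_3$ permutes the entries of $d$, $m$ and $\beta$, and fixes $\delta$, $s$ and $z$.

\subsection{The two equations}

\begin{lemma}\label{le:spin}
Equation~\eqref{eq:I} holds on $W$, and $S_3$ acts on $y$ by the sign character.
Conversely, suppose that $Q_1, Q_2, Q_3, c, m, y$ are given over $F$, that they satisfy~\eqref{eq:I}, and that $d_1 y \neq 0$.
Then the elements of $W_F$ with these invariants form a single orbit of $\Spin_8(F)$, with trivial stabilizers in the group and in its Lie algebra.
\end{lemma}
\begin{proof}
We use the following model for the $V_i$.
Let $E = K^4$, and identify $\wedge^4 E$ and $\wedge^4 E^*$ with $K$ by dual volume forms.
Put $V_1 = Ke_+ \oplus Ke_- \oplus \wedge^2 E$ and $V_2 = V_3 = E \oplus E^*$.
For $x_1 = \kappa_+e_+ + \kappa_-e_- + \omega$, $x_2 = (a,\varphi)$ and $x_3 = (b,\psi)$, let
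\begin{gather*}
n(x_1) = \kappa_+\kappa_- + \tfrac12\, \omega \wedge \omega, \qquad n(x_2) = \varphi(a), \qquad n(x_3) = \psi(b), \\
t(x_1,x_2,x_3) = \kappa_+\psi(a) + \kappa_-\varphi(b) + \omega \wedge a \wedge b + (\varphi \wedge \psi)(\omega).
\end{gather*}
If we identify $\wedge^2 E^*$ with $\wedge^2 E$ by the wedge pairing, then
\begin{equation}\label{eq:prod}
x_2x_3 = \varphi(b)\,e_+ + \psi(a)\,e_- + a \wedge b + \varphi \wedge \psi .
\end{equation}
Hence $n(x_2x_3) = n(x_2)n(x_3)$.
So this is a composition of hyperbolic forms of dimension $8$, and it is therefore isomorphic to the one given by the split octonions.
The stabilizer of $e_+$ and $e_-$ in $\Spin_8$ is $\Spin_6 = \SL(E)$.

Under a substitution $g$ in the first pair, each term of~\eqref{eq:I} is multiplied by $\det(g)^2$.
The group $\Spin_8(F)$ is transitive on the hyperbolic pairs of $V_1$, and the condition $d_1 \neq 0$ is dense.
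For both assertions, we may therefore assume that $(x_{11}, x_{12}) = (e_+, e_-)$.
Then $Q_1 = \operatorname{diag}(1,-1)$ and $d_1 = 1$.

Write $x_{2i} = (a_i, \varphi_i)$ and $x_{3i} = (b_i, \psi_i)$.
Then $R_{ij} = \psi_j(a_i)$ and $S_{ij} = \varphi_i(b_j)$.
Put $A_{ij} = \varphi_j(a_i)$, $B_{ij} = \psi_j(b_i)$, and
\[ M = \begin{pmatrix} A & R \\ S^{\top} & B \end{pmatrix}, \qquad
\Delta = a_1 \wedge a_2 \wedge b_1 \wedge b_2, \qquad \Delta' = \varphi_1 \wedge \varphi_2 \wedge \psi_1 \wedge \psi_2 . \]
The matrix $M$ records the pairings of four vectors with four covectors, so
\begin{equation}\label{eq:det}
\det M = \Delta\Delta' .
\end{equation}
We claim that~\eqref{eq:I} is a reformulation of~\eqref{eq:det}.

We have $e_+x_2 = (a,0)$, $e_-x_2 = (0,\varphi)$, $e_+x_3 = (0,\psi)$ and $e_-x_3 = (b,0)$.
It follows that $m_3 = A_{21} - A_{12}$ and $m_2 = B_{12} - B_{21}$, and hence
\begin{equation}\label{eq:AB}
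2A^{\top}\eps^{-1} = Q_2 + m_3, \qquad 2B\eps^{-1} = Q_3 + m_2 .
\end{equation}
By~\eqref{eq:prod},
\[ n(x_{21}x_{31},\, x_{22}x_{32}) = (R|S) - \Delta - \Delta' + A_{12}B_{12} + A_{21}B_{21}. \]
Interchange $x_{31}$ and $x_{32}$ and subtract.
Since $\beta_1 = 2(R|S)$, we get
\begin{equation}\label{eq:m1}
m_1 = 2(\Delta + \Delta') - \beta_1 + m_2m_3 .
\end{equation}
Next, $\Lambda_1(b,\psi) = (b,-\psi)$ and $n(\Lambda_2x_{31}, x_{32}) = m_1$.
Thus
\[ 2y = n(\Lambda_2\Lambda_1x_{31}, x_{32}) + n(\Lambda_2x_{31}, \Lambda_1x_{32}) \]
is the derivative of $m_1$ at $\kappa = 1$ along the scaling $(b_i,\psi_i) \mapsto (\kappa b_i, \kappa^{-1}\psi_i)$.
In~\eqref{eq:m1}, the terms $\Delta$ and $\Delta'$ have weights $2$ and $-2$, and the other terms have weight $0$.
So
\begin{equation}\label{eq:y}
y = 2(\Delta - \Delta') .
\end{equation}
Equation~\eqref{eq:det} is therefore equivalent to
\begin{equation}\label{eq:y2}
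y^2 = (m_1 - m_2m_3 + \beta_1)^2 - 16 \det M .
\end{equation}

It remains to expand $\det M$.
Let $\overline{X} = \eps X^{\top} \eps^{-1}$ be the adjugate of a $2 \times 2$ matrix, so that $(X|Y) = \tr(X\overline{Y})$.
We have
\[ \det M = \det A \det B + \det R \det S - \tr\bigl(\overline{A}R\overline{B}S^{\top}\bigr). \]
By~\eqref{eq:AB}, we have $4\det A = m_3^2 - d_2$, $4 \det B = m_2^2 - d_3$, and
\begin{align*}
4\tr\bigl(\overline{A}R\overline{B}S^{\top}\bigr) &= \bigl( (Q_2+m_3)\, R\, (Q_3+m_2)^{\top} \bigm| S \bigr) \\
&= \tfrac12 (s + m_2\beta_2 + m_3\beta_3 + m_2m_3\beta_1).
\end{align*}
Here we used $\beta_2 = 2(Q_2R|S)$, $\beta_3 = 2(RQ_3^{\top}|S)$ and $s = 2(Q_2RQ_3^{\top}|S)$.
Finally, $16\det R \det S = \beta_1^2 - \delta$.
The right hand side of~\eqref{eq:y2} thus equals
\[ m_1^2 + d_2m_2^2 + d_3m_3^2 - 2m_1m_2m_3 - d_2d_3 + 2T(m\beta) + 2s + \delta . \]
This proves our claim.

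By~\eqref{eq:I}, the polynomial $y^2$ is $S_3$-invariant, so $S_3$ acts on $y$ by a character.
The transposition $(12)$ interchanges $\Lambda_1$ and $\Lambda_2$, so this character is the sign.

For the converse, note that by~\eqref{eq:AB}, \eqref{eq:m1} and~\eqref{eq:y}, giving $Q_2, Q_3, c, m, y$ is the same as giving $M, \Delta, \Delta'$.
Since $y \neq 0$, one of $\Delta$ and $\Delta'$ is non-zero, say $\Delta$.
The group $\SL(E)(F)$ is simply transitive on the bases $a_1,a_2,b_1,b_2$ of volume $\Delta$, and no non-zero element of its Lie algebra kills a basis.
The covectors are then determined by $M$, and their volume is $\Delta'$ by~\eqref{eq:det}.
\end{proof}

\begin{lemma}\label{le:cube}
Equation~\eqref{eq:II} holds whenever $\delta \neq 0$.
Conversely, suppose that $d, \beta, \delta, s, z$ are given over $F$, that they satisfy~\eqref{eq:II}, and that $\delta$ and $N(d - \beta^2/\delta)$ are non-zero.
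Then the quadruples $(Q_1,Q_2,Q_3,c)$ with these invariants form a single orbit of $\SL_2(F)^3$.
The stabilizers have order $4$, and the stabilizers in the Lie algebra are trivial.
\end{lemma}
\begin{proof}
Fix $r \in F$ with $r^2 = \delta$.
A tensor with non-zero hyperdeterminant is, in a unique way, a sum of two pure tensors.
Using $\SL_2(F)^3$, we may therefore assume that $c_{111} = 1$, $c_{222} = r/2$, and that the other entries of $c$ are zero.
No element of $\SL_2^3$ interchanges the two summands, because $[\,,]$ is skew-symmetric.
So the stabilizer of $c$ is the torus of all $\bigl(\operatorname{diag}(t_i, t_i^{-1})\bigr)_i$ with $t_1t_2t_3 = 1$.
The stabilizer in the Lie algebra is the Lie algebra of this torus.

Write $Q_i = \left(\begin{smallmatrix} \alpha_i & p_i \\ p_i' & -\alpha_i \end{smallmatrix}\right)$.
For any tensor $X$, we have
\[ [X,c] = \tfrac{r}{2}X_{111} - X_{222}, \qquad \partial_c\delta\,(X) = 4r\bigl(\tfrac{r}{2}X_{111} + X_{222}\bigr). \]
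For $X = Q_1Q_2Q_3c$, we have $X_{111} = N(\alpha) + \frac r2 N(p)$ and $X_{222} = N(p') - \frac r2 N(\alpha)$.
Hence~\eqref{eq:defs} becomes
\begin{gather*}
\beta = r\alpha, \qquad d - \beta^2/\delta = pp', \\
s - N(\beta)/\delta = \tfrac{\delta}{4}N(p) - N(p'), \qquad rz = \tfrac{\delta}{4}N(p) + N(p').
\end{gather*}
Giving $d, \beta, s, z$ is thus the same as giving $\alpha$, $pp'$, $N(p)$ and $N(p')$, and~\eqref{eq:II} says precisely that $N(pp') = N(p)N(p')$.
The torus acts by $p_i \mapsto t_i^2p_i$ and $p_i' \mapsto t_i^{-2}p_i'$.
It is transitive on the triples $p$ of a given non-zero norm, with stabilizer $\mu_2 \times \mu_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th:inv}}]
Let $I = (d,m,\beta,\delta,s,y,z)$, and define $W^\circ$ by the inequalities in the definition of $Z$.
By Lemmas~\ref{le:spin} and~\ref{le:cube}, the map $I$ sends $W^\circ$ equivariantly to $Z$, and each fiber is a single orbit of $\SL_2(F)^3 \times \Spin_8(F)$.
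The stabilizer of a point has order at most $4$, so it is the kernel of the map to $H^\circ$.
The statement on Lie algebras follows from the same lemmas.
\end{proof}

\section{Solving the equations}\label{se:solve}

Let $P = \Af^{11}$ have coordinates $(\ell, g, h, \xi, \la)$, where $\ell, g, h$ are triples and $\xi, \la$ are scalars.
We let $S_3$ act linearly on $P$ by permuting the entries of each triple, fixing $\xi$, and multiplying $\la$ by the sign character.

\begin{theorem}\label{th:solve}
The formulas of Definition~\textup{\ref{def:param}} below define an $S_3$-equivariant birational morphism $\Psi$ from a dense open subset $P^\circ \subseteq P$ to $Z$.
\end{theorem}

The equivariance is the essential point, because it allows us to twist by an arbitrary cubic \'etale algebra.

\subsection{An auxiliary cubic norm}

Put $k = \la^2$ and $\nu = 1 + k$.
For $X = (f,g,h)$, where $f$, $g$ and $h$ are triples, we define
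\begin{multline*}
\NN(X) = N(f) - T\bigl(f(\nu g^2 - kh^2)\bigr) \\
+ 2\bigl(\nu^2N(g) + k\nu\, T(g^\sharp h) + k\nu\, T(gh^\sharp) + k^2N(h)\bigr),
\end{multline*}
and $X^\natural = (f', g', h')$, where
\begin{align*}
f' &= f^\sharp - \nu g^2 + kh^2, \\
g' &= \nu g^\sharp + kh^\sharp + k\, g \times h - fg, \\
h' &= -\nu g^\sharp - kh^\sharp - \nu\, g \times h - fh .
\end{align*}

\begin{lemma}\label{le:adj}
We have $X^{\natural\natural} = \NN(X)X$ and $\NN(X^\natural) = \NN(X)^2$.
\end{lemma}
\begin{proof}
These are polynomial identities, so we may work over an algebraically closed field and assume that $k\nu \neq 0$.
Choose $\rho$ and $\omega$ with $\rho^2 = \nu$ and $\omega^3 = \rho + \la$.
Then $\omega^{-3} = \rho - \la$.
Put $x = \omega(\rho g + \la h)$ and $\tilde x = \omega^{-1}(\rho g - \la h)$, and identify $X$ with the matrix
\[ \begin{pmatrix} f_1 & x_3 & \tilde x_2 \\ \tilde x_3 & f_2 & x_1 \\ x_2 & \tilde x_1 & f_3 \end{pmatrix}. \]
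Its determinant is $N(f) - T(fx\tilde x) + N(x) + N(\tilde x) = \NN(X)$.
Its adjugate is obtained by replacing $(f, x, \tilde x)$ by $(f^\sharp - x\tilde x,\ \tilde x^\sharp - fx,\ x^\sharp - f\tilde x)$.
Now $f^\sharp - x \tilde x = f'$, and
\[ \tilde x^\sharp - fx = \omega\bigl( (\rho - \la)(\nu g^\sharp + kh^\sharp - \rho\la\, g \times h) - f(\rho g + \la h) \bigr) = \omega(\rho g' + \la h'). \]
Similarly, $x^\sharp - f\tilde x = \omega^{-1}(\rho g' - \la h')$.
So $X^\natural$ is the adjugate of $X$, and the lemma follows.
\end{proof}

\subsection{The formulas}

\begin{definition}\label{def:param}
Given $(\ell,g,h,\xi,\la)$, put $k = \la^2$, $\nu = 1+k$ and $\mu = \xi^2 - \nu$.
Let
\begin{equation}\label{eq:p1}
f = -h^{-1}\bigl(\mu + \nu g^\sharp + kh^\sharp + \nu\, g \times h\bigr), \qquad X = (f,g,h).
\end{equation}
The last component of $X^\natural$ is then $\mu$.
Define triples $a, b$ and a scalar $\zeta$ by
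\begin{equation}\label{eq:p2}
(\nu a - k,\ b,\ 1) = \mu^{-1}X^\natural, \qquad \zeta = \mu^{-2}\NN(X).
\end{equation}
Next, put
\begin{equation}\label{eq:p3}
\tau = 1 + T(b), \quad \si = \frac{\zeta - \tau}{\nu}, \quad u = \frac{\xi\zeta}{\nu} - \tau - \si, \quad \Theta = \si^2 + N(a-1).
\end{equation}
Finally, with $\eta = \Theta^3N(\ell)^2$, let $\Psi(\ell,g,h,\xi,\la)$ be given by
\begin{equation}\label{eq:p4}
\begin{gathered}
z = \Theta^2N(\ell), \qquad y = \la z, \qquad \delta = u^2\eta, \qquad s = u(1+\si)\eta, \\
d = \Theta\,\ell^2a, \qquad m = \Theta\,\ell^\sharp b, \qquad \beta = uz\,\ell .
\end{gathered}
\end{equation}
We call $(\ell,g,h,\xi,\la)$ {\em admissible} if
\[ \la\,\nu\,\mu\,N(\ell)\,N(h) \neq 0 \qquad \text{and} \qquad u\,\Theta\,N(a)\,N(a-1) \neq 0 . \]
The admissible points form the open set $P^\circ$.
\end{definition}

\begin{proof}[Proof of Theorem~\textup{\ref{th:solve}}]
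The formulas are visibly $S_3$-equivariant.
We derive them in reverse order.

\step{1}{Reduction to one equation}
Let $Y \subseteq \Af^9$ be the hypersurface with coordinates $(a,b,u,\si,\la)$ and equation
\begin{equation}\label{eq:Y}
u^2 + 2u(\tau + \si) - k\si^2 = N(a) + kN(a-1) - T(ab^2) + 2N(b),
\end{equation}
where $k = \la^2$ and $\tau = 1 + T(b)$.
We also put $\Theta = \si^2 + N(a-1)$.
Equation~\eqref{eq:Y} is monic of degree $2$ in $u$, and its discriminant has degree $1$ in $a_1$.
So $Y$ is geometrically irreducible, and
\begin{equation}\label{eq:nonzero}
\text{no non-zero polynomial of degree $\leq 1$ in $u$ vanishes on $Y$.}
\end{equation}
In particular, the open subset $\Omega \subseteq \Af^3 \times Y$ defined by $\la\, u\, \Theta\, N(\ell) N(a) N(a-1) \neq 0$ is dense.

On $\Omega$, the formulas~\eqref{eq:p4} give $\beta^2/\delta = \Theta\ell^2$, $N(\beta)/\delta = u\eta$ and $z^2 = \Theta\eta$.
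Both sides of~\eqref{eq:II} are then equal to $u^2\eta^2\Theta$.
Equation~\eqref{eq:I}, divided by $\eta$, becomes
\[ k\Theta = T(ab^2) - 2N(b) - N(a) + 2uT(b) + 2u(1+\si) + u^2, \]
which is~\eqref{eq:Y}.
Moreover, $N(d) = \eta N(a)$ and $N(d - \beta^2/\delta) = \eta N(a-1)$.
Thus~\eqref{eq:p4} maps $\Omega$ into the open subset $Z_1 \subseteq Z$ where $zN(\beta) \neq 0$.

Conversely, on $Z_1$ we put
\[ a = \frac{\delta d}{\beta^2}, \quad b = \frac{\delta m}{\beta^\sharp}, \quad u = \frac{\delta^2}{N(\beta)}, \quad
1 + \si = \frac{\delta s}{N(\beta)}, \quad \la = \frac{y}{z}, \quad \ell = \frac{\beta}{uz}, \]
and $\eta = \delta/u^2$.
Equation~\eqref{eq:II} says that $z^2 = \Theta\eta$.
Hence $\Theta \neq 0$ and $N(\ell) = \eta^2/z^3 = z/\Theta^2$, and all of~\eqref{eq:p4} follows.
So~\eqref{eq:p4} is an isomorphism $\Omega \to Z_1$.
By Theorem~\ref{th:inv}, the variety $Z$ is the image of $W^\circ$.
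It is therefore irreducible, and $Z_1$ is dense in it.

\step{2}{The equation says that a determinant is a norm}
Assume that $\nu \neq 0$, and replace $u$ and $\si$ by the coordinates
\[ \zeta' = \nu(u + \tau + \si), \qquad \zeta = \nu\si + \tau . \]
Since $\nu = 1 + k$, we have
\begin{equation}\label{eq:left}
\zeta'^2 - \nu\zeta^2 = \nu^2\bigl(u^2 + 2u(\tau+\si) - k\si^2\bigr) + k\nu\tau^2 .
\end{equation}
Expanding both sides in terms of $N(a)$, $T(a^\sharp)$ and $T(a)$, we also find
\[ N(\nu a - k) + kT(\nu a - k) + 2k^2 = \nu^2\bigl(N(a) + kN(a-1)\bigr) + k\nu . \]
Together with $\tau^2 = 1 + 2T(b) + 2T(b^\sharp) + T(b^2)$, this gives
\begin{equation}\label{eq:right}
\NN(\nu a - k,\, b,\, 1) = \nu^2\bigl(N(a) + kN(a-1) - T(ab^2) + 2N(b)\bigr) + k\nu\tau^2 .
\end{equation}
By~\eqref{eq:left} and~\eqref{eq:right}, equation~\eqref{eq:Y} is equivalent to
\begin{equation}\label{eq:norm}
\NN(X_0) = \zeta'^2 - \nu\zeta^2, \qquad \text{where } X_0 = (\nu a - k,\, b,\, 1).
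\end{equation}

\step{3}{Passing to the adjugate}
Suppose that $g, h, \xi, \la$ are given with $\nu\mu N(h) \neq 0$, and apply~\eqref{eq:p1}--\eqref{eq:p3}.
Then $X_0 = \mu^{-1}X^\natural$ and $\zeta' = \xi\zeta$.
By Lemma~\ref{le:adj},
\[ \NN(X_0) = \mu^{-3}\NN(X)^2 = \mu\zeta^2 = \zeta'^2 - \nu\zeta^2 . \]
So these formulas define a rational map $\Af^8 \dashrightarrow Y$.

In the other direction, given a point of $Y$, put
\[ X = (f,g,h) = \zeta^{-1}X_0^\natural, \qquad \xi = \zeta'/\zeta, \qquad \mu = \xi^2 - \nu . \]
We have $\zeta^2\mu = \NN(X_0)$ by~\eqref{eq:norm}, and $\zeta h = -\nu(a + b^\sharp + b \times 1)$.
By~\eqref{eq:nonzero}, the functions $\nu$, $\zeta$, $\mu$ and $N(h)$ are therefore non-zero on a dense open subset of $Y$.
There, Lemma~\ref{le:adj} gives
\[ X^\natural = \zeta^{-2}\NN(X_0)X_0 = \mu X_0, \qquad \NN(X) = \zeta^{-3}\NN(X_0)^2 = \mu^2\zeta . \]
These are the equations~\eqref{eq:p2}.
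The last component of the first one is {\em linear} in $f$, and solving it gives~\eqref{eq:p1}.
So~\eqref{eq:p1}--\eqref{eq:p3} recover the given point of $Y$ from $(g,h,\xi,\la)$.

Since $Y$ is irreducible of dimension $8$, the two rational maps are mutually inverse.
Together with Step 1, this proves the theorem.
\end{proof}

\section{The construction of all exceptional triple systems}\label{se:main}

We now come to the main result.
Let $L$ be a cubic \'etale $K$-algebra.
A {\em parameter set} over $L$ consists of
\[ \ell, g, h \in L, \qquad \xi \in K, \qquad \la \in K\sqrt{\operatorname{disc} L} \subseteq K_s . \]
Since $k = \la^2$ lies in $K$, the formulas of Definition~\ref{def:param} and the notion of admissibility make sense with elements of $L$ in place of triples.

\begin{theorem}\label{th:main}
Let $K$ be an infinite field of characteristic not $2$ or $3$.
For every cubic \'etale $K$-algebra $L$ and every admissible parameter set over $L$, Construction~\textup{\ref{con:main}} gives an exceptional Freudenthal triple system
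\[ V(L;\, \ell, g, h, \xi, \la) \]
over $K$.
Every exceptional Freudenthal triple system over $K$ is isometric to one of these.
\end{theorem}

\subsection{The main construction}

\begin{construction}\label{con:main}
Number the three homomorphisms $L \to K_s$, and use them to regard elements of $L$ as triples.
Each $\ga \in \Gal(K_s/K)$ permutes these homomorphisms by some $\pi_\ga \in S_3$.
The parameter sets over $L$ are precisely the points $p \in P(K_s)$ such that
\begin{equation}\label{eq:twist}
\pi_\ga\, \ga(p) = p \qquad \text{for all } \ga \in \Gal(K_s/K).
\end{equation}
Let $p$ be an admissible one.

\step{1}{The invariants}
Compute $\Psi(p) = (d,m,\beta,\delta,s,y,z)$ by Definition~\ref{def:param}.

\step{2}{The six octonions}
Choose $w \in W^\circ(K_s)$ with $I(w) = \Psi(p)$.
The proofs of Lemmas~\ref{le:cube} and~\ref{le:spin} produce such an element by linear algebra, over the field obtained by adjoining $\sqrt{\delta}$ and $\sqrt{d_1}$ to the splitting field of $L$.

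\step{3}{Galois descent}
By~\eqref{eq:twist} and equivariance, $\pi_\ga\ga(w)$ has the same invariants as $w$.
By Theorem~\ref{th:inv}, there is a unique element
\[ n_\ga \in H^\circ(K_s)\,\pi_\ga \qquad \text{with} \qquad n_\ga\,\ga(w) = w . \]
The uniqueness implies that $(n_\ga)$ is a continuous cocycle with values in $H(K_s) \subseteq G(K_s)$.
We define
\[ V(L;\, \ell,g,h,\xi,\la) = \{ v \in V \otimes_K K_s \mid n_\ga\,\ga(v) = v \text{ for all } \ga \}, \]
with the restricted form and triple product.
This is an exceptional Freudenthal triple system over $K$.
Another choice of $w$ gives a cohomologous cocycle, and hence an isometric system.
\end{construction}

\begin{proof}[Proof of Theorem~\textup{\ref{th:main}}]
Let $V'$ be an exceptional Freudenthal triple system over $K$.
Since $K$ is infinite, $V'$ is Zariski dense in $V' \otimes K_s$.
By Lemma~\ref{le:slice}(ii), we can therefore find $v_1, v_2 \in V'$ and an isometry $V' \otimes K_s \to V \otimes K_s$ that maps the subsystem generated by $v_1$ and $v_2$ onto $C \otimes K_s$.
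This subsystem is defined over $K$.
By Lemma~\ref{le:slice}(i), the isometry thus identifies $V'$ with the fixed points of the maps $n_\ga\ga$, for a cocycle $(n_\ga)$ with values in $H(K_s)$.
Let $\pi_\ga$ be the image of $n_\ga$ in $S_3$, and let $L$ be the cubic \'etale algebra defined by the homomorphism $\ga \mapsto \pi_\ga$.

The fixed points of the maps $n_\ga\ga$ in $W \otimes K_s$ form a $K$-vector space $W'$, which is Zariski dense in $W \otimes K_s$.
By Theorem~\ref{th:solve}, the map $\Psi$ restricts to an isomorphism between dense $S_3$-stable open subsets $P_2 \subseteq P^\circ$ and $Z_2 \subseteq Z$.
Choose $w \in W'$ in the non-empty open set $I^{-1}(Z_2)$, and let $p \in P_2(K_s)$ be the point with $\Psi(p) = I(w)$.

From $n_\ga\ga(w) = w$ we get $\pi_\ga\ga(p) = p$.
So $p$ is an admissible parameter set over $L$.
If we apply Construction~\ref{con:main} to $p$ and choose this $w$ in Step 2, then Step 3 returns the cocycle $(n_\ga)$, and hence $V'$.
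\end{proof}

\begin{corollary}
Let $K$ be as in Theorem~\textup{\ref{th:main}}.
Every Brown algebra over $K$, and in particular every Brown division algebra, is isotopic to the Brown algebra of some $V(L;\, \ell,g,h,\xi,\la)$.
Every simply connected group of type $E_7$ over $K$ with trivial Tits algebras is the isometry group of such a system.
\end{corollary}
\begin{proof}
The first statement follows from Theorem~\ref{th:dict}.
The groups in the second statement are the twists of $G$ by elements of $H^1(K,G)$.
\end{proof}

\begin{remark}
We can choose $w$ so that $\ell$ generates $L$.
The pair $(L,\ell)$ is then given by a monic cubic polynomial, and the input consists of $3+3+3+1+1 = 11$ elements of $K$.
As with the Tits constructions, different inputs can give isometric systems.
We do not give a criterion for this, nor for the quartic form to be anisotropic.
\end{remark}

\subsection{Noether's problem for $E_7$}

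\begin{theorem}\label{th:noether}
Let $K$ be any field of characteristic not $2$ or $3$, and let $n \geq 3$.
Then the field $K(V^n)^G$ is purely transcendental over $K$.
\end{theorem}
\begin{proof}
We will use the no-name lemma (see \cite{CS}): if $U$ and $U'$ are representations of an algebraic group $\Gamma$, and $\Gamma$ acts on $U$ with generically trivial scheme-theoretic stabilizers, then $K(U \oplus U')^\Gamma$ is purely transcendental over $K(U)^\Gamma$.

We first show that $K(W)^{H^\circ} = K(Z)$.
Let $F$ be a separable closure of $K(Z)$.
By Theorem~\ref{th:inv}, the points of $W^\circ(F)$ above the generic point of $Z$ form a single orbit.
An invariant rational function is defined and constant on this orbit.
Its value is fixed by $\Gal(F/K(Z))$, so it lies in $K(Z)$.

By Theorem~\ref{th:solve}, it follows that $K(W)^H = K(P)^{S_3}$.
By the no-name lemma, this field is purely transcendental over the field of symmetric functions in $\ell_1,\ell_2,\ell_3$, and hence over $K$.
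Since $S_3$ acts faithfully on $Z$, Theorem~\ref{th:inv} also shows that $H$ acts on $W$ with generically trivial stabilizers.
The representation $U = C^2 \oplus V^{n-2}$ of $H$ has $W$ as a direct summand.
So $K(U)^H$ is purely transcendental over $K$.

It remains to show that restriction is an isomorphism $K(V^n)^G \to K(U)^H$.
This is the usual slice argument.
Let $v$ be the generic point of $V^n$, and let $F$ be a separable closure of $K(V^n)$.
By Lemma~\ref{le:slice}, there is a $g \in G(F)$ with $gv \in U(F)$, and it is unique up to left multiplication by $H(F)$.
In particular, $G \cdot U$ is dense, so restriction is defined and injective.

Let $\phi \in K(U)^H$.
The closed set $U_1$ where $\phi$ is undefined is $H$-stable.
Hence
\[ \dim G \cdot U_1 < \dim G - \dim H + \dim U = 133 - 37 + 16 + 56(n-2) = 56n . \]
So $\phi$ is defined at $gv$.
The value $\phi(gv)$ does not depend on $g$, so it is Galois invariant.
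It is a $G$-invariant element of $K(V^n)$ that restricts to $\phi$.
\end{proof}

\begin{corollary}
Let $K$ be a field of characteristic not $2$ or $3$.
\begin{compactenum}[\rm (i)]
\item The variety $\GL_{56}/G$ is rational over $K$.
In particular, its unramified cohomology comes from $K$ in every degree.
\item If $R$ is a local $K$-algebra with infinite residue field $\kappa$, then the map $H^1(R,G) \to H^1(\kappa,G)$ is surjective.
\item If $K_1, \dots, K_r$ are the completions of $K$ at pairwise inequivalent non-trivial absolute values, then $H^1(K,G) \to \prod_i H^1(K_i,G)$ is surjective.
\end{compactenum}
\end{corollary}
\begin{proof}
Statement (i) is the case $n = 56$ of Theorem~\ref{th:noether}.
So some dense open subset $O$ of $\GL_{56}/G$ is open in an affine space.
Over a field $\kappa \supseteq K$, every $G$-torsor is the fiber of $\GL_{56} \to \GL_{56}/G$ over the points of some $\GL_{56}(\kappa)$-orbit.
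If $\kappa$ is infinite, this orbit meets $O$.
For (ii), lift the coordinates of such a point to $R$.
For (iii), note that the orbits over $K_i$ are open by the implicit function theorem, and apply weak approximation in affine space.
\end{proof}

\section{Brown division algebras and the Rost invariant}\label{se:rost}

The Rost invariant attaches to each exceptional Freudenthal triple system a class in $H^3(K, \mathbb{Q}/\Z(2))$; see \cite{GMS}.
We show that it cannot be used to classify the systems of Theorem~\ref{th:main}.

\begin{theorem}\label{th:rost}
There are a field $K$ of characteristic $0$ and two exceptional Freudenthal triple systems over $K$ that have anisotropic quartic forms and the same Rost invariant, but non-isomorphic isometry groups.
In particular, the corresponding Brown division algebras are not isotopic.
\end{theorem}

We use Laurent series as in Tits' paper \cite{T}.
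The arithmetic input is the following example of Merkurjev \cite{M}, whose derivation we recall.

\begin{lemma}\label{le:merk}
There are a field $K_0$ of characteristic $0$, a division algebra $A = (a_1,b_1) \otimes (a_2,b_2) \otimes (a_3,b_3)$ over $K_0$, and an element $c \in K_0^*$, such that $(c) \cup [A] = 0$ and $c \notin K_0^{*2}\Nrd(A^*)$.
\end{lemma}
\begin{proof}
By Shapiro, Tignol and Wadsworth \cite[\S 5]{STW}, there are a field $E$ of characteristic $0$, an extension $E' = E(\sqrt{a_1},\sqrt{a_2},\sqrt{a_3})$ of degree $8$, and an element $c \in E^*$ which is a norm from each $E(\sqrt{a_i})$ but does not lie in $E^{*2}N_{E'/E}(E'^*)$.
Let $K_0 = E(\!(b_1)\!)(\!(b_2)\!)(\!(b_3)\!)$.
Since $(c) \cup (a_i) = 0$ for each $i$, we have $(c) \cup [A] = 0$.

The algebra $A$ is a valued division algebra with residue field $E'$.
Each element of $A^*$ is a product of an element of $E'^*$, a monomial in the standard square roots of the $b_i$, and a unit with residue $1$.
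The reduced norms of the last two factors are squares.
So $E^* \cap K_0^{*2}\Nrd(A^*) = E^{*2}N_{E'/E}(E'^*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th:rost}}]
Let $K_0$, $A$ and $c$ be as in Lemma~\ref{le:merk}, and let $K = K_0(\!(t)\!)$.

\step{1}{The two systems}
The group $G$ contains $\SL_8/\mu_2$, and its Lie algebra has the $\Z/2$-grading $\mathfrak{sl}_8 \oplus \wedge^4 K_0^8$.
A Chevalley involution $\theta$ preserves this grading and acts on $\mathfrak{sl}_8$ by $X \mapsto -X^{\top}$.

The tensor products of three signed permutation matrices of size $2$ are orthogonal of determinant $1$.
Their images form a subgroup $(\Z/2)^6$ of $\SL_8/\mu_2$ that commutes with $\theta$.
The square classes of the $a_i$ and $b_i$ define a cocycle $\chi$ with values in this subgroup, which twists the matrix algebra into $A$.
It twists the Lie algebra of $G$ into a graded Lie algebra
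\[ \g = \m \oplus \p, \qquad \m = \mathfrak{sl}_1(A), \]
over $K_0$.
The involution $\theta$ descends to $\g$ and induces an outer automorphism of $\m$.

For $f \in K^*$, multiply $\chi$ by a Kummer cocycle of $f$ with values in the center $\mu_8$ of $\SL_8$, and let $V_f$ be the resulting twist of $V$.
The group $\mu_8$ acts on $\wedge^4$ through its fourth power.
So the isometry group of $V_f$ has Lie algebra
\[ \g_f = \m_K \oplus \sqrt{f}\, \p_K . \]
We will show that $V_t$ and $V_{ct}$ have the required properties.

\step{2}{The Rost invariants agree}
Let $G'$ be the isometry group of $V_t$.
There is a homomorphism $\SL_1(A_K) \to G'$, and $V_{ct}$ is the twist of $V_t$ by the class of $c$ in $H^1(K,\SL_1(A)) = K^*/\Nrd(A_K^*)$.
The difference of the two Rost invariants is the Rost invariant of the image of this class in $H^1(K,G')$; see \cite[Lemme 7]{Gi}.
Every normalized invariant of $\SL_1(A)$ with values in $H^3(-,\mathbb{Q}/\Z(2))$ is a multiple of $x \mapsto (x) \cup [A]$; see \cite{GMS}.
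So the difference is zero.

\step{3}{The quartic forms are anisotropic}
No non-zero element of $\m$ or of $\p$ is $\ad$-nilpotent in $\g$.
Indeed, by the graded Jacobson--Morozov theorem, such an element would belong to an $\mathfrak{sl}_2$-triple whose semisimple element lies in $\m$.
That would be a non-zero element of $A$ of trace zero with eigenvalues in $\mathbb{Q}$, which is impossible in a division algebra.

Let $f \in \{t, ct\}$, and let $\operatorname{ord}$ be the $t$-adic order on $\g_f$, with values in $\frac12\Z$.
The leading term of a non-zero $x \in \g_f$ is $f^{\operatorname{ord}(x)}x_0$, where $x_0$ is a non-zero element of $\m$ or of $\p$.
Since $\ad x_0$ is not nilpotent,
\begin{equation}\label{eq:ord}
\operatorname{ord}(x) \text{ is the least valuation of an eigenvalue of } \ad x .
\end{equation}
In particular, $\g_f$ has no non-zero nilpotent elements, so the isometry group of $V_f$ is anisotropic.
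A non-zero vector with $q(v) = 0$ is unstable, since $q$ generates the ring of invariants.
By Kempf's theorem \cite{Ke}, it would be destabilized by a cocharacter defined over $K$.
Hence $q$ is anisotropic on $V_f$.

\step{4}{The Lie algebras are not isomorphic}
Suppose that $\g_t \to \g_{ct}$ is an isomorphism over $K$.
By~\eqref{eq:ord}, it preserves $\operatorname{ord}$.
On the leading terms of order $0$ and $\frac12$, it induces an automorphism $\phi_0$ of $\m$ and a $K_0$-linear bijection $\phi_1$ of $\p$.
For $X \in \m$ and $Y, Y' \in \p$, these satisfy
\[ \phi_1[X,Y] = [\phi_0X, \phi_1Y], \qquad \phi_0[Y,Y'] = c\,[\phi_1Y, \phi_1Y'] . \]
After composing with $\theta$ if necessary, we may assume that $\phi_0$ is conjugation by some $a \in A^*$.

Twisting $\wedge^4$ by $\chi$ gives an absolutely irreducible representation $\varrho$ of $\GL_1(A)$ on $\p$.
By Schur's lemma, $\phi_1 = b\,\varrho(a)$ for some $b \in K_0^*$.
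We also have
\[ [\varrho(a)Y, \varrho(a)Y'] = \Nrd(a)\; a[Y,Y']a^{-1}, \]
since over a splitting field this holds both for $\SL_8$ and for scalars.
It follows that $cb^2\Nrd(a) = 1$, which contradicts Lemma~\ref{le:merk}.

Similar systems have isomorphic isometry groups.
The last statement of the theorem therefore follows from Theorem~\ref{th:dict}.
\end{proof}

\end{document}
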